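\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmi}{Theorem I}
\newtheorem*{thmii}{Theorem II}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Sharp separation of phases]{Sharp separation of the free boundaries in a two phase problem for general nonlocal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider minimizers and almost minimizers of the two phase Bernoulli functional for an arbitrary symmetric L\'evy operator with symbol comparable to $|\xi|^{2s}$, $0<s<1$. We prove that they are $C^{0,s}$ and that the sets $\{u>0\}$ and $\{u<0\}$ lie at a positive distance, for which we give a lower bound of optimal order. The proof rests on a Wiener--Hopf inequality for disjoint sets, which also gives the sharp Friedland--Hayman inequality for these operators.
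\end{abstract}

\maketitle

\section{Introduction}

Let $0<s<1$ and $a=1-2s$. The Caffarelli--Silvestre extension \cite{CS} turns the two phase Bernoulli problem for $(-\Delta)^s$ in $\R^n$ into the problem of minimizing
\begin{equation}\label{E:thin}
\int |y|^a|\nabla U|^2\,dx\,dy+\int_{\{y=0\}}\lambda^+\chi_{\{U>0\}}+\lambda^-\chi_{\{U<0\}}\,dx
\end{equation}
in a domain of $\R^{n+1}$. The one phase version was introduced in \cite{CRS}. Allen and Petrosyan \cite{AP} for $s=1/2$, and Allen \cite{A} for all $s$, proved that the two free boundaries of a minimizer of \eqref{E:thin} are disjoint. Allen and Smit Vega Garcia \cite{AS} extended this to almost minimizers. All of these proofs take place in the extension and depend on monotonicity formulas.

Here we treat operators for which neither tool is available. Let $\nu$ be a symmetric Borel measure on $\R^n\setminus\{0\}$ such that, for some $\Lambda\ge1$,
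\begin{equation}\label{E:symbol}
\Lambda^{-1}|\xi|^{2s}\le \psi(\xi):=\int(1-\cos h\cdot\xi)\,d\nu(h)\le\Lambda|\xi|^{2s}.
\end{equation}
With $\Delta_hu(x)=u(x+h)-u(x)$, put
\[
Lu=-\frac12\int(\Delta_hu+\Delta_{-h}u)\,d\nu(h),\qquad
\E(u,v)=\frac12\iint\Delta_hu\,\Delta_hv\,d\nu(h)\,dx,
\]
and $\E(u)=\E(u,u)$. Condition \eqref{E:symbol} says exactly that $\E$ is comparable to the square of the $\dot H^s$ norm; see \cite{FR} for this class. The measure $\nu$ need not be homogeneous, and it may be singular, as it is for $L=\sum_i(-\partial_i^2)^s$.

Let $D$ be bounded and open, let $f\in L^\infty(D)$, and let $\lambda^\pm:D\to[\Lambda^{-1},\Lambda]$ be measurable. Put $F(x,t)=\lambda^+(x)\chi_{\{t>0\}}+\lambda^-(x)\chi_{\{t<0\}}$. Our functional is
\begin{equation}\label{E:J}
J(u)=\frac12\iint_{\{x\in D\text{ or }x+h\in D\}}|\Delta_hu|^2\,d\nu(h)\,dx+\int_D F(x,u)-2fu\,dx ,
\end{equation}
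with $u$ prescribed outside $D$. The free boundaries are $\Gamma^\pm=\partial\{\pm u>0\}$.

We need only a weak form of minimality. Write $\ell(\phi)=\E(u,\phi)-\int f\phi$. For $0\le\kappa\le1$, we call $u\in L^\infty(\R^n)\cap H^s_{\rm loc}(D)$ a \emph{$\kappa$-minimizer} in $D$ if
\begin{equation}\label{E:min}
2\ell(\phi)+\Lambda\E(\phi)+\int_D F(x,u+\phi)-F(x,u)\,dx\ \ge\ -\kappa r^n
\end{equation}
for every ball $B_r(x_0)\subset D$ and every bounded $\phi\in H^s(\R^n)$ with compact support in $B_r(x_0)$. Bounded minimizers of \eqref{E:J} are $0$-minimizers. So are the traces of minimizers of \eqref{E:thin}; see Remark \ref{R:ext}.

\subsection*{Motivation and Applications}
For general kernels the existing theory concerns mainly one phase. Ros-Oton and Weidner \cite{RW1} proved $C^{0,s}$ regularity and nondegeneracy of nonnegative minimizers when $d\nu/dh\asymp|h|^{-n-2s}$, and they studied the free boundary in \cite{RW2}. Snelson and Teixeira \cite{ST} allowed measurable kernels $K(x,y)$, and for two phases they proved H\"older continuity. Separation is the step that reduces the local study of two phases to that of one. To our knowledge it has been proved only for the fractional Laplacian.

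A second motivation is the lack of a sharp nonlocal form of the estimate of Alt, Caffarelli and Friedman \cite{ACF}. Terracini, Verzini and Zilio \cite{TVZ} proved a monotonicity formula for $(-\Delta)^s$ whose exponent is defined by an optimal partition problem, and showed that this exponent lies in $(0,s]$; see also \cite{TTV}. To show that it equals $s$ one needs a fractional version of the Friedland--Hayman inequality \cite{FH}.

\subsection*{Main Results}
For $M\ge2$ define
\[
r_M=\begin{cases}M^{-1/s}&\text{if } s<1/2,\\ (M\log M)^{-2}&\text{if } s=1/2,\\ M^{-1/(1-s)}&\text{if } s>1/2.\end{cases}
\]

\begin{thmi}
Let $n\ge1$, $0<s<1$, and assume \eqref{E:symbol}. There are $\kappa_0,c>0$, depending only on $n,s,\Lambda$, with the following property. If $u$ is a $\kappa_0$-minimizer in $B_2$ and $\|u\|_{L^\infty(\R^n)}+\|f\|_{L^\infty(B_2)}\le M$ with $M\ge 2$, then $u\in C^{0,s}(B_{3/2})$ and
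\[
\dist\big(\{u>0\}\cap B_1,\ \{u<0\}\cap B_1\big)\ge c\,r_M .
\]
In particular $\Gamma^+\cap\Gamma^-\cap B_1=\emptyset$.
\end{thmi}

For every $s$ the order $r_M$ is attained by minimizers of \eqref{E:J}, already with $n=1$ and $L=(-\Delta)^s$ (Proposition \ref{P:sharp}). For the measurable kernels of \cite{ST} the phases can touch, at least when $s<1/2$ (Proposition \ref{P:example}). Thus translation invariance cannot simply be dropped.

Our substitute for the monotonicity formulas is Lemma \ref{L:WH}, an inequality for a random walk and two arbitrary disjoint sets. For complementary half-lines it reduces to the classical Wiener--Hopf identity of Sparre Andersen and Spitzer \cite{SA,Sp,Fe}. It has the following consequence.

\begin{thmii}
Assume \eqref{E:symbol}. Let $u,v:\R^n\to[0,1]$ be measurable with $Lu\le1$, $Lv\le1$ and $uv=0$ in $B_1$. Then
\[
\Big(\frac1{|B_r|}\int_{B_r}u\Big)\Big(\frac1{|B_r|}\int_{B_r}v\Big)\le C(n,s,\Lambda)\,r^{2s}\qquad\text{for }0<r\le1 .
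\]
\end{thmii}

The exponent is optimal, as truncations of $(x_1^\pm)^s$ show for $L=(-\Delta)^s$. Theorem II does not by itself separate the phases, since each phase grows exactly like $r^s$. We prove Theorem I by showing that the two error terms discarded in the proof of Theorem II cannot both be small over a long range of scales.

\subsection*{Outline of Paper}
\begin{itemize}
\item[-] Section \ref{S:prelim} collects facts about $L$ and its heat kernel.
\item[-] Sections \ref{S:reg} and \ref{S:nondeg} establish optimal regularity and nondegeneracy.
\item[-] Section \ref{S:WH} contains the Wiener--Hopf inequality and the proof of Theorem II.
\item[-] Section \ref{S:sep} contains the proof of Theorem I.
\item[-] The appendices contain the two examples.
\end{itemize}

\subsection*{Notation and Terminology}
$B_r(x)$ is the open ball in $\R^n$, $B_r=B_r(0)$, and $u^\pm=\max\{\pm u,0\}$. The total mass of a measure $\mu$ is $|\mu|$, and $\delta_0$ is the Dirac mass. We write $\nu*u(x)=\int u(x+h)\,d\nu(h)$. Equations and inequalities involving $L$ are meant in the sense of distributions. Cutoff functions are smooth with values in $[0,1]$. Unless stated otherwise, $c$ and $C$ depend only on $n,s,\Lambda$.

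The rescaling
\begin{equation}\label{E:rescale}
u_r(x)=r^{-s}u(x_0+rx),\qquad f_r(x)=r^sf(x_0+rx),\qquad \nu_r(E)=r^{2s}\nu(rE)
\end{equation}
preserves \eqref{E:symbol} and \eqref{E:min}, with the same $\Lambda$ and $\kappa$.

\section{The operator and its heat kernel}\label{S:prelim}

The facts in this section are standard. Averaging \eqref{E:symbol} over $\xi\in B_{1/r}$ gives $\int\min\{1,|h|^2/r^2\}\,d\nu\le Cr^{-2s}$. Summing over dyadic annuli, we get for $0\le\beta<2s<\gamma$
\begin{equation}\label{E:moments}
\int_{|h|>r}|h|^\beta d\nu\le C_\beta r^{\beta-2s},\qquad \int_{|h|\le r}|h|^\gamma d\nu\le C_\gamma r^{\gamma-2s}.
\end{equation}
We will use the product rule
\begin{equation}\label{E:product}
L(\eta w)=\eta Lw+wL\eta-I(\eta,w),\qquad I(\eta,w)=\int\Delta_h\eta\,\Delta_hw\,d\nu(h).
\end{equation}
Since $1+s>2s$, the term $I(\eta,w)$ is bounded if $\eta\in C_c^\infty$ and $w$ is bounded and $C^{0,s}$ near $\supp\eta$.

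Let $p_t$ be the symmetric probability density with Fourier transform $e^{-t\psi}$, and let $P_tw=p_t*w$.

\begin{lemma}\label{L:heat}
Let $r=t^{1/2s}$. Then $p_t=m_t*\pi_t$, where $\pi_t$ is a probability measure and
\[
|\nabla^km_t(x)|\le C_kr^{-n-k}(1+|x|/r)^{-n-1}\qquad(k\ge0).
\]
In particular $\|\nabla^kp_t\|_{L^1}\le C_kr^{-k}$ and $p_t\le Cr^{-n}$. Moreover $p_t\ge cr^{-n}$ in $B_{cr}$.
\end{lemma}

\begin{proof}
By scaling let $t=1$. Let $\psi_1$ be the part of the integral \eqref{E:symbol} over $|h|\le1$. Then $e^{-(\psi-\psi_1)}$ is the Fourier transform of a compound Poisson law $\pi_1$. By \eqref{E:moments}, $\psi_1\ge\psi-C$ and $|\nabla^k\psi_1|\le C_k(1+|\xi|)$ for $k\ge1$. Hence $\widehat m_1=e^{-\psi_1}$ lies in a fixed bounded subset of the Schwartz space. Finally $p_1(0)\ge c$ and $|\nabla p_1|\le C$ by Fourier inversion.
\end{proof}

\begin{lemma}\label{L:compact}
Any sequence $\nu_j$ satisfying \eqref{E:symbol} has a subsequence converging vaguely on $\R^n\setminus\{0\}$ to a measure $\nu$ satisfying \eqref{E:symbol}. Along it, for $\phi\in C_c^\infty(\R^n)$ and any $t_j\to0$,
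\[
L_j\phi\to L\phi\quad\text{and}\quad t_j^{-1}(P^j_{t_j}\phi-\phi)\to-L\phi\quad\text{uniformly in }\R^n.
\]
\end{lemma}

\begin{proof}
By \eqref{E:moments} the $\nu_j$ are locally bounded. The regions $|h|<\eps$ and $|h|>1/\eps$ contribute uniformly little to $\psi_j(\xi)$ and to $L_j\phi(x)$, which gives pointwise convergence of both. The functions $L_j\phi$ are uniformly Lipschitz and $O(|x|^{-2s})$ at infinity, so they converge uniformly. Finally $|P^j_t\phi-\phi+tL_j\phi|\le t^2\|L_j^2\phi\|_\infty\le C_\phi t^2$.
\end{proof}

The next lemma is Kato's inequality with its nonlocal remainder.

\begin{lemma}\label{L:kato}
Let $w\in L^\infty(\R^n)$ satisfy $Lw\le b$ in an open set $O$, where $b\ge0$ is a constant. Suppose that for each $\beta>0$ we have $w\le\beta$ outside some compact subset of $O$. Then
\[
Lw^+\le b-\chi_{\{w>0\}}\,\nu*w^-\qquad\text{in }\R^n.
\]
\end{lemma}

\begin{proof}
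Let $\Phi$ be smooth and convex, with $0\le\Phi'\le1$ and $\Phi=0$ on $(-\infty,\beta]$. Since $\Phi(y)=\Phi(y^+)$, we have $\Phi(y)-\Phi(x)\ge\Phi'(x)(y-x+y^-)$. For small $\eps$ the mollification $w_\eps$ satisfies $Lw_\eps\le b$ wherever $w_\eps>\beta$. Hence $L\Phi(w_\eps)\le b-\Phi'(w_\eps)\,\nu*w_\eps^-$ everywhere. Integrate against a nonnegative test function, let $\eps\to0$ and then $\Phi(t)\to t^+$, and use Fatou's lemma.
\end{proof}

\section{Optimal Regularity}\label{S:reg}

Let $u$ be a $\kappa$-minimizer in $B_2$. Using $t\phi$ in \eqref{E:min} and optimizing over $t\in\R$ gives
\begin{equation}\label{E:morrey}
|\ell(\phi)|\le Cr^{n/2}\E(\phi)^{1/2}\qquad\text{for }\phi\in C_c^\infty(B_r(x_0)),\ B_r(x_0)\subset B_2.
\end{equation}
Nothing else about $u$ is used in this section. Let $\omega(r)$ be $r^{2s}$, $r\log(e+1/r)$ or $r$, according as $s<1/2$, $s=1/2$ or $s>1/2$. The definition of $r_M$ gives
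\begin{equation}\label{E:rM}
M\omega(r)\le Cr^s\quad\text{and}\quad M\le Cr^{-s}\qquad\text{for }0<r\le r_M.
\end{equation}
Fix a cutoff $\eta\in C_c^\infty(B_{8/5})$ with $\eta=1$ in $B_{3/2}$.

\begin{theorem}\label{T:reg}
Assume \eqref{E:morrey} and $\|u\|_\infty+\|f\|_\infty\le M$ with $M\geq 2$. Then $w=\eta u$ satisfies $\|w\|_{C^{0,s}(\R^n)}\le CM$, and
\begin{gather}
|Lw-\eta(Lu-f)|\le CM\quad\text{in }\R^n,\label{E:comm}\\
\|LP_tw\|_\infty\le C(t^{-1/2}+M)\quad\text{for }0<t\le1,\label{E:LPt}\\
|\Delta_hw|\le C|h|^s+CM\omega(|h|)\quad\text{for }|h|\le3.\label{E:modulus}
\end{gather}
\end{theorem}

\begin{proof}
We begin with a general fact. Suppose $v$ is bounded and $\|LP_tv\|_\infty\le At^{-1/2}+B$ for $t\le1$. We have
\begin{equation}\label{E:rep}
v=P_1v+\int_0^1LP_tv\,dt,\qquad LP_tv=p_{t/2}*LP_{t/2}v.
\end{equation}
By Lemma \ref{L:heat}, $|\Delta_hLP_tv|\le C\min\{1,|h|t^{-1/2s}\}(At^{-1/2}+B)$. Integrating in $t$,
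\begin{equation}\label{E:general}
|\Delta_hv|\le CA|h|^s+C(B+\|v\|_\infty)\,\omega(|h|)\qquad\text{for }|h|\le3.
\end{equation}

Now let $\zeta\in C_c^\infty(B_{7/4})$ be a fixed cutoff, $r=t^{1/2s}\le1$, and $\phi=m_t(x-\cdot)$. A partition of unity splits $\zeta\phi$ into pieces $\phi_i$, $i\in\mathbb Z^n$, supported in balls of radius $r/10$ inside $B_2$. By Lemma \ref{L:heat} we may arrange that $\E(\phi_i)^{1/2}\le Cr^{-n/2-s}(1+|i|)^{-n-1}$. Then \eqref{E:morrey} gives
\begin{equation}\label{E:main}
|\ell(\zeta\phi)|\le Cr^{-s}=Ct^{-1/2}.
\end{equation}
By \eqref{E:product},
\[
L(m_t*(\zeta u))(x)=\ell(\zeta\phi)+\int f\zeta\phi+\int u\,\big(I(\zeta,\phi)-\phi L\zeta\big).
\]
Since $\|\Delta_h\phi\|_{L^1}\le C(|h|/r)^s$, \eqref{E:moments} gives $\|I(\zeta,\phi)\|_{L^1}\le Cr^{-s}$. Convolving with $\pi_t$, we find $\|LP_t(\zeta u)\|_\infty\le CMt^{-1/2}$. Choose $\zeta=1$ in $B_{5/3}$. Then \eqref{E:general} shows that $\|u\|_{C^{0,s}(B_{5/3})}\le CM$.

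It follows that $\|w\|_{C^{0,s}}\le CM$ and $|I(\eta,u)|\le CM$, which proves \eqref{E:comm}. Combining \eqref{E:comm} with \eqref{E:main} for $\zeta=\eta$ gives \eqref{E:LPt}. Then \eqref{E:general} gives \eqref{E:modulus}.
\end{proof}

To rescale down to $r_M$ we must also control the tail of $w$. Estimating it in absolute value would lose a logarithm when $s\le1/2$, so we argue as in Cotlar's inequality.

\begin{corollary}\label{C:tail}
For $0<r\le r_M$ we have $\big|\int_{|h|>r}\Delta_hw\,d\nu(h)\big|\le Cr^{-s}$ in $\R^n$.
\end{corollary}

\begin{proof}
Let $t=r^{2s}$, so that $M\le Ct^{-1/2}$. By \eqref{E:LPt}, \eqref{E:rep} and Lemma \ref{L:heat},
\begin{gather*}
|w-P_tw|\le Cr^s,\qquad|LP_tw|\le Cr^{-s},\\
|\nabla^2P_tw|\le CM+Ct^{-1/2}\int_t^1\tau^{-1/s}d\tau\le Cr^{s-2}.
\end{gather*}
By \eqref{E:moments}, the part of $LP_tw$ coming from $|h|\le r$ is $O(r^{-s})$. Hence so is the part coming from $|h|>r$. Replacing $P_tw$ by $w$ in the latter costs at most $Cr^s\nu(\{|h|>r\})\le Cr^{-s}$.
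\end{proof}

\section{Nondegeneracy}\label{S:nondeg}

The competitor in the next proof goes back to Alt and Caffarelli \cite{AC}. We use it to estimate volumes, because the Harnack inequality may fail for singular $\nu$.

\begin{theorem}\label{T:nondeg}
For each $K\ge2$ there are $\eps,\kappa>0$, depending only on $n,s,\Lambda,K$, with the following property. If $u$ is a $\kappa$-minimizer in $B_2$ with $\|u\|_\infty+\|f\|_\infty\le K$, then
\begin{equation}\label{E:nondeg}
\sup_{B_r(x_0)}u^\pm\ge\eps r^s\qquad\text{whenever }x_0\in B_{1/2},\ \pm u(x_0)>0,\ 0<r\le1/2.
\end{equation}
\end{theorem}

\begin{proof}
Constants may depend on $K$. It suffices to treat $u^+$. Fix an integer $m>n/s$ and put $\delta=2^{-m-2}$. Let $u(x_0)>0$. We show that $\sup_{B_r(x_0)}u\le\eps r^s$ implies the same bound with $\delta r$ in place of $r$. Iterating would give $u(x_0)\le0$, so this proves the theorem.

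Rescale by \eqref{E:rescale}. Then $u(0)>0$, $u\le\eps$ in $B_1$, and $|f|\le K$. By Theorem \ref{T:reg}, $|u(x)-u(y)|\le C|x-y|^s$ for $x\in B_1$ and $y\in\R^n$. Let $\zeta$ be a cutoff with $\zeta=0$ in $B_1$ and $\zeta=1$ outside $B_2$. For $\rho\le1/4$ put
\[
v=u-\eps\zeta(\cdot/\rho),\qquad z=v^+\chi_{B_1},\qquad V(\rho)=|\{u>0\}\cap B_\rho|.
\]
Then $0\le z\le\eps$, and $z$ vanishes outside $\{u>0\}\cap B_{2\rho}$. Adding $\pm z/(2\Lambda)$ to $u$ does not change $F(x,u)$, so \eqref{E:min} gives
\begin{equation}\label{E:ellz}
|\ell(z)|\le\tfrac14\E(z)+\Lambda\kappa .
\end{equation}
We have $(v-z)z=0$, $v-z\le0$ in $B_1$, and $v-z\le C|x|^s$ outside $B_1$. Therefore
\[
\E(v-z,z)=-\iint z(x)\,(v-z)(x+h)\,d\nu(h)\,dx\ge-C\int z .
\]
Since $|L(\zeta(\cdot/\rho))|\le C\rho^{-2s}$, it follows that
\[
\E(z)\le\E(v,z)+C\int z\le\ell(z)+C\rho^{-2s}\int z .
\]
With \eqref{E:ellz} this yields $\E(z)\le C\rho^{-2s}\eps V(2\rho)+C\kappa$.

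Next use $\phi=-z$ in \eqref{E:min}. The function $u-z$ is nonnegative where $z>0$ and vanishes on $\{u>0\}\cap B_\rho$. Hence
\[
\Lambda^{-1}V(\rho)\le2|\ell(z)|+\Lambda\E(z)+\kappa\le C\rho^{-2s}\eps V(2\rho)+C\kappa .
\]
Apply this with $\rho=2^{-2},\dots,2^{-m-1}$ and take $\kappa=\eps^m$. We obtain $V(2\delta)\le C\eps^m$.

If $x\in B_\delta$ and $u(x)=b>0$, then $u>0$ in $B_{cb^{1/s}}(x)$, and this ball lies in $B_{2\delta}$ for small $\eps$. So $b\le C\eps^{ms/n}$, which is at most $\eps\delta^s$ for small $\eps$.
\end{proof}

\section{A Wiener--Hopf Inequality}\label{S:WH}

Let $p$ be a probability density on $\R^n$, let $0<\theta<1$, and let $\Omega^+,\Omega^-$ be disjoint Borel sets. Define the measures
\[
\mu_0^\pm=\delta_0,\qquad\mu^\pm_{k+1}=\chi_{\Omega^\pm}\,(p*\mu_k^\pm),\qquad G^\pm=\sum_{k\ge0}\theta^k\mu_k^\pm ,
\]
and $\alpha^\pm=\chi_{\R^n\setminus\Omega^\pm}\,(\theta p*G^\pm)$. Thus $G^\pm$ is the discounted Green measure of the random walk with step $p$ killed on leaving $\Omega^\pm$, and $\alpha^\pm$ is its exit measure. The masses $|\mu^\pm_k|$ are nonincreasing in $k$. The measure $G^\pm-\delta_0$ is absolutely continuous and concentrated on $\Omega^\pm$, and
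\begin{equation}\label{E:green}
(\delta_0-\theta p)*G^\pm=\delta_0-\alpha^\pm .
\end{equation}

\begin{lemma}\label{L:WH}
$(1-\theta)\,|G^+|\,|G^-|+(\alpha^+*G^-)(\R^n\setminus\Omega^-)\le1$.
\end{lemma}

\begin{proof}
Let $\mu=(\delta_0-\theta p)*G^+*G^--\delta_0$. Convolution is commutative, so \eqref{E:green} gives two formulas:
\[
\mu=(G^--\delta_0)-\alpha^+*G^-=(G^+-\delta_0)-\alpha^-*G^+ .
\]
By the first, $\mu=-\alpha^+*G^-$ outside $\Omega^-$. By the second, $\mu\le0$ on $\Omega^-$, because $\Omega^-$ is disjoint from $\Omega^+$. Since $\mu(\R^n)=(1-\theta)|G^+||G^-|-1$, the lemma follows.
\end{proof}

Subsolutions give lower bounds for $G^\pm$.

\begin{lemma}\label{L:test}
Take $p=p_\tau$ and $\theta=e^{-q\tau}$ with $q,\tau>0$. Let $U\ge0$ be bounded and vanish outside a Borel set $E\subset\Omega^\pm$. Suppose $(L+q)U\le b-g$ in $\R^n$, where $b\ge0$ is a constant and $g\ge0$ is locally integrable. Then
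\[
\theta P_\tau U(0)+\int_EW\,d(G^\pm-\delta_0)\le b\tau\,G^\pm(E),\qquad W=\int_0^\tau e^{-qt}P_tg\,dt .
\]
\end{lemma}

\begin{proof}
Duhamel's formula, applied to mollifications of $U$, gives $U+W\le\theta P_\tau U+b\tau$ almost everywhere. As $U=0$ outside $E$, we get $U+\chi_EW\le\theta P_\tau U+b\tau\chi_E$. Integrate this against $G^\pm-\delta_0$. Since $U$ vanishes outside $\Omega^\pm$, \eqref{E:green} gives $\int\theta P_\tau U\,dG^\pm=\int U\,d(G^\pm-\delta_0)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem II]
Let $\zeta$ be a cutoff with $\zeta=0$ in $B_{1/2}$ and $\zeta=1$ outside $B_{3/4}$. Put $U=(u-\zeta)^+$ and $V=(v-\zeta)^+$. By Lemma \ref{L:kato}, $(L+1)U\le C$ and $(L+1)V\le C$ in $\R^n$. After a change on a null set, $\Omega^+=\{U>0\}$ and $\Omega^-=\{V>0\}$ are disjoint Borel sets. For $\tau\le1$, Lemmas \ref{L:test} and \ref{L:WH} with $q=1$ give
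\[
P_\tau U(0)\,P_\tau V(0)\le C\tau^2|G^+||G^-|\le C\tau .
\]
In $B_{1/2}$ we have $U=u$ and $V=v$. The lower bound in Lemma \ref{L:heat} now proves the theorem for $r=c\tau^{1/2s}\le c$. For $r\ge c$ it is trivial.
\end{proof}

\begin{corollary}[Friedland--Hayman inequality]\label{C:FH}
Let $u,v\ge0$ be locally bounded, not almost everywhere zero, and homogeneous of degrees $\gamma_1,\gamma_2\in[0,2s)$. If $uv=0$, $Lu\le0$ and $Lv\le0$ in $\R^n$, then $\gamma_1+\gamma_2\ge2s$.
\end{corollary}

\begin{proof}
By \eqref{E:moments}, Theorem II applies to small multiples of $u\chi_{B_2}$ and $v\chi_{B_2}$. Let $r\to0$.
\end{proof}

For $L=(-\Delta)^s$ equality holds for $(x_1^\pm)^s$. Thus complementary half-spaces minimize the sum of the characteristic exponents of two disjoint cones.

\section{Separation of the Free Boundaries}\label{S:sep}

We first exclude contact, using only the equation and nondegeneracy.

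\begin{theorem}\label{T:sep}
Let $w\in C^{0,s}(\R^n)$ have compact support. Suppose that $Lw$ is bounded in $\{w\ne0\}$ and that $w$ satisfies \eqref{E:nondeg} for some $\eps>0$. Then $0\notin\partial\{w>0\}\cap\partial\{w<0\}$.
\end{theorem}

\begin{proof}
Suppose otherwise. Constants may now depend on $w$. Let $\Omega^\pm=\{\pm w>0\}$. By Lemma \ref{L:kato},
\begin{equation}\label{E:strict}
Lw^-\le C,\qquad Lw^+\le C-g,\qquad\text{where }g=\chi_{\Omega^+}\,\nu*w^- .
\end{equation}
By \eqref{E:nondeg} and H\"older continuity, for $r\le1/2$ the ball $B_r$ contains a ball of radius $cr$ on which $w^+\ge cr^s$. The same holds for $w^-$.

\emph{Step 1: the size of the Green measures.}
Let $\tau=1/N$ with $N$ a large integer, and define $\mu_k^\pm$ using $p=p_\tau$. For $\tau^{1/2s}\le r\le1$, let $G_r^\pm$ be the Green measures with $\theta=\exp(-\tau r^{-2s})$. We write $G^\pm$ and $\alpha^+$ for the measures with $r=1$. Note that $G^\pm\ge G_r^\pm$.

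Let $\zeta\in C_c^\infty(B_1)$ be a cutoff with $\zeta=1$ in $B_{1/2}$, and let $\zeta_r=\zeta(\cdot/r)$. We have $|w|\le C|x|^s$, $|L\zeta_r|\le C(r+|x|)^{-2s}$ and $|I(\zeta_r,w^\pm)|\le Cr^{-s}$. So by \eqref{E:product} and \eqref{E:strict}, the function $U=\zeta_rw^\pm$ satisfies $(L+r^{-2s})U\le Cr^{-s}$. By Lemma \ref{L:heat}, $P_\tau U(0)\ge c\tau^{1/2}$. Lemma \ref{L:test} therefore gives
\begin{equation}\label{E:lower}
G^\pm(B_r)\ge G^\pm_r(B_r)\ge c\,r^s\tau^{-1/2}.
\end{equation}
Lemma \ref{L:WH} turns the lower bound for $G_r^-$ into the upper bound
\begin{equation}\label{E:upper}
|G_r^+|\le Cr^s\tau^{-1/2}.
\end{equation}
For $1\le k\le N$ take $r^{2s}=k\tau$. Then $|G_r^+|\ge e^{-1}k|\mu_k^+|$, so $|\mu_k^+|\le Ck^{-1/2}$. For $k>N$ we use $|\mu_k^+|\le|\mu_N^+|$. Also $\mu_k^+\le p_{(k-i)\tau}*\mu_i^+$ with $i=\lfloor k/2\rfloor$. Hence for all $k\ge1$,
\begin{equation}\label{E:muk}
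e^{-k\tau}|\mu_k^+|\le Ck^{-1/2},\qquad e^{-k\tau}\|\mu_k^+\|_{L^\infty}\le Ck^{-1/2}(k\tau)^{-n/2s}.
\end{equation}

\emph{Step 2: the choice of scales.}
Consider the measures
\[
\sigma=\chi_{\R^n\setminus\Omega^-}\,(\alpha^+*G^-),\qquad
\tilde\sigma=\tau^{-1/2}\Big(\int_0^\tau e^{-t}P_tg\,dt\Big)(G^+-\delta_0).
\]
Lemma \ref{L:WH} gives $|\sigma|\le1$. Lemma \ref{L:test} with $U=w^+$, together with \eqref{E:strict} and \eqref{E:upper}, gives $|\tilde\sigma|\le C$. Both bounds are independent of $\tau$.

Given $j$, take $\tau=\tau_j$ so small that $[j\tau^{1/2s},1/j]$ contains $j$ radii $r$ for which the annuli $\{r/j<|x|<jr\}$ are disjoint. For one of these radii, $r_j$, the annulus has $(\sigma+\tilde\sigma)$-measure at most $C/j$.

Rescale $w$ and $\nu$ by $r_j$ as in \eqref{E:rescale}, obtaining $w_j$ and $\nu_j$. Push all the other measures forward by $x\mapsto x/r_j$, and mark them with the index $j$. The time step becomes $t_j=\tau_jr_j^{-2s}\to0$. The discount factor $\theta_j=e^{-\tau_j}$ satisfies $(1-\theta_j)/t_j\to0$. Put $H_j=t_j^{1/2}G_j^+$ and $g_j=\chi_{\{w_j>0\}}\,\nu_j*w_j^-$. Then
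\begin{equation}\label{E:vanish}
\sigma_j(E)+\tilde\sigma_j(E)\to0\qquad\text{for every compact }E\subset\R^n\setminus\{0\},
\end{equation}
and, away from the origin,
\begin{equation}\label{E:tilde}
\tilde\sigma_j\ge\frac12\Big(\frac1{t_j}\int_0^{t_j}P^j_tg_j\,dt\Big)H_j .
\end{equation}

\emph{Step 3: the blow-up.}
Split the series for $H_j$ according to whether $kt_j\le\delta$ or $kt_j>\delta$. Since $\frac12+\frac n{2s}>1$, \eqref{E:muk} gives, for $t_j\le\delta\le1$ and every Borel set $E$,
\[
H_j(E)\le C\delta^{1/2}+C_\delta|E| .
\]
Along a subsequence, $H_j$ thus converges vaguely to an absolutely continuous measure $H$. By \eqref{E:lower}, $H\ne0$. We may also assume that $w_j\to v$ locally uniformly and that $\nu_j$ converges as in Lemma \ref{L:compact}. From now on $\nu$ and $L$ denote the limits.

Nondegeneracy has three consequences. First, $0$ lies in the closure of both phases of $v$, and $v(0)=0$. Second, a compact set disjoint from $\overline{\{\pm v>0\}}$ is disjoint from $\{\pm w_j>0\}$ for large $j$. Third, every ball $B_r(x)$ with $x\in\partial\{\pm v>0\}$ contains a ball of radius $cr$ inside $\{\pm v>0\}$. So $\partial\{\pm v>0\}$ has no density points and is a null set. It follows that
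\begin{equation}\label{E:S}
S:=\supp H\subset\overline{\{v>0\}},\qquad v>0\quad H\text{-almost everywhere}.
\end{equation}

\emph{Step 4: the measure $H*\nu$ vanishes outside $S$.}
It is absolutely continuous, so it does not charge $\partial\{v<0\}$. It remains to treat the open sets $\{v<0\}$ and $O=\R^n\setminus(S\cup\overline{\{v<0\}})$.

Let $\phi\in C_c^\infty(\{v<0\})$ with $0\le\phi\le v^-/2$, and let $\zeta\in C_c^\infty(\{v>0\})$ be a cutoff. For large $j$ we have $g_j\ge\zeta\,\nu_j*\phi=-\zeta L_j\phi$. The right side converges uniformly to the smooth compactly supported function $\zeta\,\nu*\phi$. Hence
\[
\frac1{t_j}\int_0^{t_j}P^j_tg_j\,dt\ge\zeta\,\nu*\phi-o(1)\qquad\text{uniformly}.
\]
Integrate against $H_j$ over $\supp\zeta$. By \eqref{E:vanish} and \eqref{E:tilde} we get $\int\zeta\,\nu*\phi\,dH=0$. As $\zeta$ is arbitrary, \eqref{E:S} gives $\int\phi\,d(H*\nu)=0$. So $H*\nu$ vanishes on $\{v<0\}$.

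Now let $\phi\in C_c^\infty(O)$ be a cutoff, and choose $\delta>0$ with $E=\supp\phi+\overline{B_\delta}\subset O$. Then $0\notin E$, and $E$ is disjoint from $\{w_j<0\}$ for large $j$. By \eqref{E:lower},
\[
\sigma_j(E)\ge G_j^-(B_\delta)\int\phi\,d\alpha_j^+\ge c\,\delta^s\,t_j^{-1/2}\int\phi\,d\alpha_j^+ .
\]
Together with \eqref{E:vanish} and \eqref{E:green}, this shows that
\[
\int\phi_j\,dH_j=t_j^{-1/2}\int\phi\,d\alpha_j^+\to0,\qquad\text{where }\phi_j=t_j^{-1}\big(\theta_jP^j_{t_j}\phi-\phi\big).
\]
We have $\phi_j\ge0$ outside $\supp\phi$, and $\phi_j\to-L\phi$ uniformly by Lemma \ref{L:compact}. On $S$ we have $-L\phi=\nu*\phi$. So for any compactly supported cutoff $\zeta$ equal to $1$ on $\supp\phi$,
\[
0\le\int\zeta\,\nu*\phi\,dH=\lim_j\int\zeta\phi_j\,dH_j\le\lim_j\int\phi_j\,dH_j=0 .
\]
Thus $H*\nu$ vanishes on $O$ as well.

\emph{Step 5: conclusion.}
By Step 4, $S+\supp\nu\subset S$. Since $\nu$ is symmetric, the closed group $\{h:S+h=S\}$ contains $\supp\nu$. If this group were a proper subgroup of $\R^n$, there would be $\xi\ne0$ with $h\cdot\xi\in2\pi\mathbb Z$ for all its elements $h$. Then $\psi(\xi)=0$, contrary to \eqref{E:symbol}. As $S$ is nonempty, we conclude that $S=\R^n$. This contradicts \eqref{E:S}, because the open set $\{v<0\}$ is nonempty.
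\end{proof}

\begin{corollary}\label{C:uniform}
For each $K\ge2$ there is $\rho\in(0,1)$, depending only on $n,s,\Lambda,K$, such that no $\rho$-minimizer in $B_2$ with $\|u\|_\infty+\|f\|_\infty\le K$ takes both signs in $B_\rho$.
\end{corollary}

\begin{proof}
Otherwise there are $(1/j)$-minimizers $u_j$, with data $\nu_j,f_j,\lambda_j^\pm$, that take both signs in $B_{1/j}$. By Theorem \ref{T:reg} and Lemma \ref{L:compact}, we may assume that $w_j=\eta u_j$ converges uniformly to a compactly supported $w\in C^{0,s}$, and that $\nu_j\to\nu$. By Theorem \ref{T:nondeg}, $w$ satisfies \eqref{E:nondeg}, and $0$ lies on the boundary of both of its phases.

Let $\phi\in C_c^\infty(\{w\ne0\})$. On $\supp\phi$ the functions $|u_j|$ are bounded away from zero for large $j$. So for small $t>0$ independent of $j$, adding $\pm t\eta\phi$ does not change the sign of $u_j$. Then \eqref{E:min} gives $|\ell_j(\eta\phi)|\le C_\phi t+C/(jt)$, whence $\ell_j(\eta\phi)\to0$. By \eqref{E:comm}, $|\int wL\phi|\le CK\|\phi\|_{L^1}$. Thus $Lw$ is bounded in $\{w\ne0\}$, which contradicts Theorem \ref{T:sep}.
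\end{proof}

\begin{proof}[Proof of Theorem I]
The regularity was proved in Theorem \ref{T:reg}. Let $x,y\in B_1$ with $u(x)>0>u(y)$, and let $x_0$ be a zero of $u$ on the segment joining them. Put $r=r_M/20$ and $B=B_{3r}(x_0)\subset B_{5/4}$. By \eqref{E:modulus} and \eqref{E:rM}, $|u|\le Cr^s$ in $B$.

The function $u\chi_B$ is a $\kappa_0$-minimizer in $B_{2r}(x_0)$, with $f$ replaced by $f+T$, where $T=\nu*(u\chi_{\R^n\setminus B})$. In $B_{2r}(x_0)$ we have, with $w=\eta u$,
\[
T=\int_{|h|>r}\Delta_hw\,d\nu+w\,\nu(\{|h|>r\})+\int_{|h|>r}(u-w-u\chi_B)(\cdot+h)\,d\nu .
\]
The first term is $O(r^{-s})$ by Corollary \ref{C:tail}. The other two are $O(r^{-s}+M)$, since $|u|\le Cr^s$ in $B$ and $u=w$ in $B_{3/2}$. By \eqref{E:rM}, $|f+T|\le Cr^{-s}$.

After the rescaling \eqref{E:rescale}, $u\chi_B$ therefore satisfies the bound in Corollary \ref{C:uniform} with $K$ depending only on $n,s,\Lambda$. Take $\kappa_0$ to be the corresponding $\rho$. Then $u$ does not take both signs in $B_{\rho r}(x_0)$, so $|x-y|\ge\rho r_M/20$.
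\end{proof}

\begin{remark}\label{R:ext}
Theorem I contains the separation theorem of \cite{A}. Let $U$ minimize \eqref{E:thin} in the ball of radius $4$ of $\R^{n+1}$. Let $u$ be its trace multiplied by a cutoff equal to $1$ on $B_3$, and let $V$ be the even extension of $u$ from \cite{CS}. The difference $U-V$ solves $\operatorname{div}(|y|^a\nabla(U-V))=0$ on each side of $\{y=0\}$ and vanishes on $B_3$. So its weighted normal derivatives are bounded on $B_2$. Hence, for a multiple $L$ of $(-\Delta)^s$ and a bounded $f$, we have $\int|y|^a\nabla U\cdot\nabla\Phi=\ell(\phi)$ whenever $\Phi$ has compact support and its trace $\phi$ is supported in $B_2$. Let $\Phi$ be the extension of $\phi$ times a cutoff, so that its energy is at most $C\E(\phi)$. This gives \eqref{E:min} with $\kappa=0$ and a suitable $\Lambda$.

For the almost minimizers of \cite{AS}, the same computation and the energy bound proved there give \eqref{E:min} with an error $o(r^n)$, so Theorem I applies after a dilation. The further statement in \cite{A} on the sign of $U$ in a solid ball concerns the extension and has no counterpart for general $L$.
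\end{remark}

\appendix

\section{Proof of Sharpness}

\begin{proposition}\label{P:sharp}
Let $n=1$, $L=(-\Delta)^s$ and $\lambda^\pm=1$. For all large $M$ there are $f$ and a minimizer $u$ of \eqref{E:J} in $B_2$ with $\|u\|_\infty+\|f\|_\infty\le M$ and $\dist(\{u>0\}\cap B_1,\{u<0\}\cap B_1)\le Cr_M$.
\end{proposition}

\begin{proof}
Let $v$ be odd, smooth and positive on $(0,\infty)$, and equal to $1$ on $[1,\infty)$. On $(0,1/10)$ let $v$ equal $x^{2s}$, $x\log(1/x)$ or $x$, according as $s<1/2$, $s=1/2$ or $s>1/2$. Then $v\in H^s_{\rm loc}$.

We claim that $Lv$ is bounded. This is clear for $s>1/2$. For $s\le1/2$ and $0<x,h<1/20$, we have $(\Delta_hv+\Delta_{-h}v)(x)=x^{2s}k(h/x)$. Here $k$ is continuous, $O(h^2)$ at $0$, and $O(\log h)$ at infinity. So $Lv$ is bounded on $\R\setminus\{0\}$. It has no singular part at $0$, since points have zero $H^s$ capacity when $s\le1/2$.

Put $N=cM$ with $c$ small, and $f=NLv$. If $w\in H^s(\R)$ vanishes outside $B_2$, then $J(Nv+w)$ equals a constant plus $\E(w)+|\{Nv+w\ne0\}\cap B_2|$. Let $w$ minimize this quantity, and put $u=Nv+w$ and $Z=\{u=0\}\cap B_2$. Comparison with $0$ and with $w+t\phi$ gives
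\[
\E(w)\le|Z|,\qquad|\E(w,\phi)|\le|\{\phi\ne0\}|^{1/2}\E(\phi)^{1/2}.
\]
Taking $\phi=(\pm w-b)^+$ with $b\ge0$ gives $\E(\phi)\le|\{\pm w>b\}|$. The Sobolev inequality and Stampacchia's iteration then yield $\|w\|_\infty\le C$. Theorem \ref{T:reg}, applied to $w$ with zero forcing term, gives $\|w\|_{C^{0,s}(B_{3/2})}\le C$. In particular $\|u\|_\infty+\|f\|_\infty\le M$, and $u$ has the sign of $x$ wherever $N|v|>C$.

Let $s\ge1/2$ and $x_0\in Z$, so that $|x_0|\le C/N$. Within distance $1/N$ of $x_0$ we have $v'=1$ if $s>1/2$, and $v'\ge\frac12\log N$ if $s=1/2$. Take $d=C'r_M$ with $C'$ large; then $d\le1/N$ for large $M$. The increments of $Nv$ from $x_0$ to $x_0\pm d$ exceed in size those of $w$, which are at most $Cd^s$. So $u(x_0-d)<0<u(x_0+d)$.

Let $s<1/2$ and $d=\max_Z|x|$. At some point of $Z$ we have $|w|=b:=Nd^{2s}$, so $|w|\ge b/2$ on an interval of length $cb^{1/s}$. By the Sobolev inequality,
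\[
cN^{1/s}d^2=cb^{1/s}\le\|w\|_{L^{2/(1-2s)}}^2\le C\E(w)\le Cd .
\]
Thus $d\le Cr_M$, while $u>0$ on $(d,1)$ and $u<0$ on $(-1,-d)$.
\end{proof}

\section{Kernels without Translation Invariance}

\begin{proposition}\label{P:example}
Let $n=1$, $s<1/2$ and $\lambda^\pm=1$. There is a symmetric kernel $K(x,y)\asymp|x-y|^{-1-2s}$ for which \eqref{E:J}, with $K(x,x+h)\,dh$ in place of $d\nu(h)$, has a bounded minimizer in $B_2$ with $0\in\Gamma^+\cap\Gamma^-$.
\end{proposition}

\begin{proof}
Let $K=|x-y|^{-1-2s}$ if $xy>0$, and $K=\beta|x-y|^{-1-2s}$ otherwise, where
\[
\beta=\int_0^\infty\frac{dy}{(1+y)^{1+2s}}\bigg/\int_0^\infty\frac{1+y^s}{(1+y)^{1+2s}}\,dy\in(0,1).
\]
Let $\E_K$ be the associated form and $v=\operatorname{sgn}(x)|x|^s$. Since $(x^+)^s$ is $s$-harmonic on $(0,\infty)$, the choice of $\beta$ gives $\E_K(v,\phi)=0$ for $\phi\in C_c^\infty(\R\setminus\{0\})$. By density this holds for all $\phi\in H^s$ with compact support.

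Put $u=Nv\chi_{B_3}$, and choose the bounded function $f$ so that $\E_K(u,\phi)=\int f\phi$ for all $\phi\in H^s$ vanishing outside $B_2$. For such $\phi$ let $Z=\{u+\phi=0\}\cap B_2$. On $Z$ we have $\phi^2=N^2|x|^{2s}$, so the fractional Hardy inequality gives
\[
J(u+\phi)-J(u)=\E_K(\phi)-|Z|\ge c\int\frac{\phi^2}{|x|^{2s}}\,dx-|Z|\ge(cN^2-1)|Z| .
\]
Hence $u$ is a minimizer for large $N$.
\end{proof}

\end{document}
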